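\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Blow-up rates of K\"ahler-Ricci flow]{Curvature blow-up rates of K\"ahler-Ricci flow on Fano $G$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a Fano compactification of a complex reductive group $G$. We prove that the curvature of the normalized K\"ahler-Ricci flow on $M$, with any initial metric, grows exponentially if and only if an explicit invariant $\kappa$ of the moment polytope is positive. For semisimple $G$ this means that $M$ is $K$-unstable. On the two $\mathrm{SO}_4(\C)$-manifolds where Li, Tian and Zhu found type II singularities, we determine the exact blow-up rate for invariant initial metrics. The singularity model there is the product of $\C^2$ with a non-flat complete Calabi-Yau metric on $\C^4$.
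\end{abstract}
\maketitle

\section{Introduction}

On a Fano manifold $M$, the normalized K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\partial\omega(t)}{\partial t}=-\mathrm{Ric}(\omega(t))+\omega(t),\qquad \omega(0)=\omega_0\in2\pi c_1(M),
\end{equation}
exists for all time \cite{Cao}. It converges to a possibly singular K\"ahler-Ricci soliton \cite{TZh,CW,Bam}, and the limit does not depend on $\omega_0$ \cite{CSW,HL}. The solution is of type II if
$$Q(t)=1+\max_M|\Rm(\omega(t))|$$
is unbounded.

The first solutions of type II were found by Li, Tian and Zhu \cite{LTZ}. They considered Fano $G$-manifolds, that is, smooth Fano $G\times G$-equivariant compactifications of a connected complex reductive group $G$. They proved that $Q$ is unbounded whenever such a manifold carries no K\"ahler-Ricci soliton. This applies to two compactifications of $\mathrm{SO}_4(\C)$ and one of $\mathrm{Sp}_4(\C)$. Tian and Zhu \cite{TZ} extended the theorem to horosymmetric manifolds and described the limit, and Li and Li \cite{LL} computed the semistable degeneration of a $G$-manifold. Further examples are in \cite{Del3,LPY,MT}. In complex dimension two, by contrast, every finite time singularity of the K\"ahler-Ricci flow is of type I \cite{CCHZ,XZ}.

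These works on type II solutions do not say how fast the curvature grows, nor what is seen at the scale of the largest curvature. We address both questions. Let $K$ be a maximal compact subgroup of $G$. Let $P_+$ be the positive part of the polytope of $(M,K_M^{-1})$, $\pi(y)dy$ its Duistermaat-Heckman measure, and $2\rho$ the sum of the positive roots. Let $\Lambda$ be the minimum point, on the closed Weyl chamber $\fa_+$, of
\begin{equation}\label{H}
x\mapsto\log\int_{P_+}e^{\la y-2\rho,x\ra}\pi(y)\,dy .
\end{equation}
This vector describes the semistable degeneration in \cite{LL}. Put
$$\kappa=\max\{\alpha(\Lambda)\,|\,\alpha\text{ is a simple root}\},$$
with $\kappa=0$ if $G$ is a torus. For semisimple $G$, $\kappa>0$ exactly when $M$ is $K$-unstable, by the barycenter criterion of \cite{Del2}.

\begin{theo}\label{main}
Let $M$ be a Fano $G$-manifold. There is a constant $C_M$ such that every solution of \eqref{krf} satisfies
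\begin{equation}\label{rates}
\frac\kappa6\le\liminf_{t\to\infty}\frac{\log Q(t)}t\le\limsup_{t\to\infty}\frac{\log Q(t)}t\le C_M\,\kappa .
\end{equation}
If $\omega_0$ is $K\times K$-invariant, then $\kappa/6$ can be replaced by $\kappa/3$. If $\omega_0$ is $K\times K$-invariant and $M$ admits no K\"ahler-Ricci soliton, then even when $\kappa=0$,
\begin{equation}\label{poly}
\limsup_{t\to\infty}t^{-1/3}Q(t)>0 .
\end{equation}
\end{theo}

In particular, on the three examples of \cite{LTZ} the curvature grows exponentially for every initial metric. On two of them we find the exact rate. Let $M_1,M_2$ be the $\mathrm{SO}_4(\C)$-manifolds in Cases (2) and (3) of \cite[Section 6.1]{LTZ}. Set
$$q_1(p)=6-p,\qquad q_2(p)=\min\{6-p,\,10-3p\},$$
and let $\lambda_i$ be the unique positive solution of
\begin{equation}\label{lambda}
\int_0^3(p-2)\,p^2q_i(p)^3e^{\lambda p}\,dp=0 .
\end{equation}

\begin{theo}\label{so4}
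Let $M=M_i$ and $\lambda=\lambda_i$, $i=1,2$. Every solution of \eqref{krf} satisfies $\liminf t^{-1}\log Q(t)\ge\lambda$. If $\omega_0$ is $K\times K$-invariant, the following hold.
\begin{itemize}
\item[(a)] $C^{-1}e^{\lambda t}\le Q(t)\le Ce^{\lambda t}$ for all $t\ge0$.
\item[(b)] There is a point $o\in M$ such that, for any $t_j\to\infty$, a subsequence of $(M,e^{\lambda t_j}\omega(t_j),o)$ converges smoothly to the product of flat $\C^2$ with a complete, non-flat, Ricci-flat K\"ahler metric on $\C^4$. Identifying $\C^4$ with the space of $2\times2$ matrices $z$, this metric is uniformly equivalent to
\begin{equation}\label{model}
(1+|z|^{2/3})^{-1}\ddb|z|^2+\ddb|\det z|^2 .
\end{equation}
\end{itemize}
\end{theo}

For the unnormalized flow, with extinction time $T$, part (a) says that $\max|\Rm|$ is comparable to $(T-t)^{-1-\lambda}$. Non-flat Calabi-Yau metrics on $\C^n$ with maximal volume growth were constructed by Y.~Li \cite{Li}, Conlon-Rochon \cite{CR} and Sz\'ekelyhidi \cite{Sz}. Their constructions, and the bubbling picture for K\"ahler-Einstein metrics in \cite{dBS}, suggested the scales used below. To our knowledge, Theorem \ref{so4} is the first determination of the rate or of a singularity model for a type II solution of \eqref{krf}.

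The proof of Theorem \ref{main} has two steps. We first show that the K\"ahler potential drifts along the Weyl chamber with velocity $\Lambda$ (Propositions \ref{drift} and \ref{general}). We then show that a drift away from the wall of a root crushes a copy of $\mathrm{SL}_2(\C)$ or $\mathrm{PGL}_2(\C)$, which forces large curvature (Proposition \ref{lower}). The main point in Theorem \ref{so4} is a maximum principle for a moment map (Lemma \ref{barrier}), which leads to a description of the metric up to a bounded factor at all scales.

Section 2 collects notation and three estimates. Section 3 treats the potentials. Theorem \ref{main} is proved in Section 4 and Theorem \ref{so4} in Section 5.

\section{Preliminaries on $G$-manifolds and the flow}

Positive constants $c,C$ may depend on $M$ and $\omega_0$, but not on time. We write $f\asymp f'$ if $cf\le f'\le Cf$. We use $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$ and $|\nabla f|^2=g^{i\bar j}f_i\overline{f_j}$, and put $n=\dim M$.

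\subsection{Potentials}
The following facts are taken from \cite{AK,Del1,LZZ}. Let $\fa$ be the non-compact part of a Cartan subalgebra, $r=\dim\fa$, $\mathfrak M$ the character lattice and $\Phi_+$ the set of positive roots. A nonzero invariant $n$-vector field $\theta$ trivializes $K_M^{-1}$ over $G$. There is a Weyl-invariant polytope $P$, with dominant part $P_+$, such that $H^0(M,K_M^{-m})$ is spanned by the sections $f\theta^m$, where $f$ is a matrix coefficient of an irreducible representation $V_\mu$ with $\mu\in mP_+\cap\mathfrak M$. The point $2\rho$ is interior to $P_+$.

We write the flow as $\omega(t)=\ddb\psi_t$ on $G$, where $|\theta|^2=e^{-\psi_t}$ is a Hermitian metric on $K_M^{-1}$ and $\int_Ge^{-\psi_t}dV_G=1$ for a Haar measure $dV_G$. Define the Ricci potential $h$ by
\begin{equation}\label{h}
e^{h}\omega^n\Big/\!\int_M\omega^n=e^{-\psi}dV_G,\qquad\text{so that}\qquad\partial_t\psi=-h+\int_Ghe^{-\psi}dV_G .
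\end{equation}
By Perelman's estimates \cite{ST}, $|h|+|\nabla h|+|\Delta h|\le C$, and balls of radius $R\le1$ have volume at least $cR^{2n}$. In particular, $|\partial_t\psi|\le C$, and the injectivity radius is at least $cQ^{-1/2}$.

We identify a $K\times K$-invariant function $f$ with the Weyl-invariant function $x\mapsto f(\exp(x/2))$ on $\fa$. If $\omega$ is invariant, then $\psi$ is convex, $\nabla\psi$ maps the interior of $\fa_+$ diffeomorphically onto that of $P_+$, and
\begin{equation}\label{MA}
\pi(\nabla\psi)\det D^2\psi=e^{-h-\psi}J,\qquad J(x)=\prod_{\gamma\in\Phi_+}\sinh^2\frac{\gamma(x)}2 .
\end{equation}
Here $\pi$ is the multiple of $\prod_{\gamma\in\Phi_+}\la\gamma,y\ra^2$ with integral $1$ on $P_+$, and $dV_G$ corresponds to $J\,dx$. Delcroix's formula for the complex Hessian gives, for invariant functions,
\begin{equation}\label{lap}
\Delta f=\psi^{ij}f_{ij}+2\sum_{\gamma\in\Phi_+}\frac{\la\gamma,Df\ra}{\la\gamma,D\psi\ra},\qquad\la\nabla f,\nabla f'\ra=\psi^{ij}f_if'_j .
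\end{equation}

For $\xi\in\fa_+$ we define a $K\times K$-invariant model potential by
$$\Psi_\xi(x)=v(x-\xi)+2\rho(\xi)\quad(x\in\fa_+),\qquad v(x)=\max_{y\in P_+}\la y,x\ra .$$
The potential of a fixed smooth metric on $K_M^{-1}$ is $\Psi_0+O(1)$.

\subsection{The vector $\Lambda$}
The function \eqref{H} is strictly convex and proper, so $\Lambda$ is well defined. Let $\ell(y)=\la y,\Lambda\ra+\mathrm{const}$ be such that $\nu_\Lambda=e^\ell\pi\,dy$ is a probability measure, and let $\bar y_\Lambda$ be its barycenter. Then $\Lambda$ is characterized by
\begin{equation}\label{KKT}
\bar y_\Lambda-2\rho=\sum_{\alpha\text{ simple}}c_\alpha\alpha,\qquad c_\alpha\ge0,\qquad c_\alpha\,\alpha(\Lambda)=0 .
\end{equation}
By \cite{Del2,LZZ}, $M$ admits a K\"ahler-Ricci soliton if $\Lambda$ is central and all $c_\alpha$ are positive. Hence if there is no soliton, some $c_\alpha$ vanishes.

\subsection{Three estimates}
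The first two lemmas are the usual parabolic Schwarz lemma and Bernstein estimate. We need to keep track of their constants.

\begin{lem}\label{schwarz}
Let $(Y,\omega_Y)$ be a compact K\"ahler manifold and $\Phi:M\to Y$ holomorphic. Suppose that $t_0\ge3$ and $\omega(t_0)=\Phi^*\omega_Y+\ddb\varphi$. Then
$$\Phi^*\omega_Y\le Ce^{k\osc\varphi}\,\omega(t),\qquad t\in[t_0-2,t_0],$$
where $k$ depends only on $(Y,\omega_Y)$ and $C$ is independent of $\Phi$.
\end{lem}

\begin{proof}
Put $\Theta=\tr_\omega\Phi^*\omega_Y$ and $\varphi_t=\varphi+\psi_t-\psi_{t_0}$. Then $(\partial_t-\Delta)\log\Theta\le C_Y\Theta$ and $(\partial_t-\Delta)\varphi_t\ge\Theta-C$. Take $k=3C_Y+2$ and consider $(t-t_0+3)\log\Theta-k\varphi_t$ on $[t_0-3,t_0]$. At a maximum point, either $t=t_0-3$ or $\Theta\le C$. The claim follows.
\end{proof}

\begin{lem}\label{bern}
Let $R\le1\le\Gamma$. Let $0\le\chi\le1$ be smooth on $M\times[t_0-R^2,t_0]$, with $|\nabla\chi|^2+|(\partial_t-\Delta)\chi|\le\Gamma R^{-2}$. Let $z$ be a time-independent holomorphic map to $\C^k$ near $\operatorname{supp}\chi$, possibly defined only up to sign. Then at time $t_0$,
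$$\chi^2|\nabla z|^2\le C\,\Gamma R^{-2}\sup_{\operatorname{supp}\chi}|z|^2 .$$
\end{lem}

\begin{proof}
We have $(\partial_t-\Delta)|z|^2=-|\nabla z|^2$ and $(\partial_t-\Delta)|\nabla z|^2\le-|\nabla\nabla z|^2$. By Cauchy-Schwarz, $(\partial_t-\Delta)(\chi^2|\nabla z|^2)\le6\Gamma R^{-2}|\nabla z|^2$. Apply the maximum principle on $\{\chi>0\}$ to $R^{-2}(t-t_0+R^2)\chi^2|\nabla z|^2+7\Gamma R^{-2}|z|^2$.
\end{proof}

\begin{lem}\label{jets}
Fix a time and $D\ge2$. Let $(z_1,\dots,z_k,w_1,\dots,w_{n-k})$ be holomorphic coordinates at $p$. Suppose that, at $p$, $|\nabla w_j|\le D$ and $\omega^n$ has density at most $\delta$. Then at $p$,
\begin{equation}\label{detg}
\det(g_{i\bar j})_{i,j\le k}\le D^C\delta .
\end{equation}
Suppose also that $f$ is holomorphic on $B(p,D^{-1})$, possibly up to sign, with $|\nabla f|\le D$ there and $df(p)=0$. Then
\begin{equation}\label{dethess}
|\det(\partial_{z_i}\partial_{z_j}f)(p)|\le D^CQ^{k/2}\delta .
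\end{equation}
\end{lem}

\begin{proof}
The left side of \eqref{detg} equals $|dw_1\wedge\dots\wedge dw_{n-k}|^2$ times the determinant of the whole metric. This proves \eqref{detg}. Next, pull $f$ back by the exponential map to the ball of radius $cD^{-1}Q^{-1/2}$. It is harmonic, so the Schauder estimate in harmonic coordinates gives $|\nabla\nabla f|(p)\le CD^2Q^{1/2}$. The left side of \eqref{dethess} is at most $C|\nabla\nabla f|^k\det(g_{i\bar j})_{i,j\le k}$.
\end{proof}

We also use the interior estimate of Sherman and Weinkove \cite[Theorem 1.1, Corollary 1.2]{SW}. If a K\"ahler-Ricci flow is $N$-equivalent to a fixed metric on a fixed coordinate ball for a fixed length of time, then at the final time $|\Rm|\le CN^4$ on the half ball, and all derivatives of the metric are bounded there in terms of $N$.

\section{Drift of K\"ahler potentials}

The main result of this section is the following.

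\begin{prop}\label{drift}
Suppose that $\omega_0$ is $K\times K$-invariant. Then there are $x_t\in\fa_+$ with $|\psi_t-\Psi_{x_t}|\le C$ on $G$, and they have the following properties.
\begin{itemize}
\item[(a)] $x_t=t\Lambda+O(1+\sqrt t)$.
\item[(b)] $\alpha(x_t)\le C$ for each simple root $\alpha$ with $c_\alpha>0$.
\item[(c)] $\la\mathcal C(x_t-t\Lambda),\Lambda\ra=O(1)$, where $\mathcal C$ is the covariance matrix of $\nu_\Lambda$.
\item[(d)] If $\kappa=0$ and some $c_\alpha$ vanishes, then $a_t=\max_{\alpha\text{ simple}}\alpha(x_t)$ satisfies $a_t\ge\log t-C$ along a sequence $t\to\infty$.
\end{itemize}
\end{prop}

Let $w=\psi_t-\log J$, a convex function on the interior of $\fa_+$, and let $x_t$ be its minimum point. Let $u_t$ be the Legendre transform of $\psi_t$. We regard $h$ as a function of $y=\nabla\psi_t$. By \eqref{MA}, $\nabla\psi_t$ carries the probability measure $e^{-w}dx$ to $\nu_t=e^h\pi\,dy$.

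The next lemma follows Wang-Zhu \cite{WZ} and Donaldson \cite{Don}; see \cite{Del1,TZ} for $G$-manifolds. We include the proof.

\begin{lem}\label{C0}
We have $|w(x_t)|\le C$ and $w(x)\ge c|x-x_t|-C$. Moreover,
\begin{equation}\label{u}
|u_t(y)-\la y-2\rho,x_t\ra|\le C\quad\text{on }P_+ .
\end{equation}
\end{lem}

\begin{proof}
Put $w_0=w(x_t)$ and $S=\{w\le w_0+1\}$. The function $\psi_t$ is uniformly Lipschitz, and $J(x+x')\ge J(x)$ for $x,x'\in\fa_+$. So $S$ contains a ball of fixed radius, and $\int e^{-w}=1$ gives $w_0\ge-C$.

On $S$ we have $\det D^2w\ge\det D^2\psi_t\ge ce^{-w_0}$. John's lemma and the comparison principle give $|S|\le Ce^{w_0/2}$. By convexity, $1=\int e^{-w}\le Ce^{-w_0}|S|$, so $w_0\le C$. The convex set $S$ now has bounded volume and contains a fixed ball. Hence it has bounded diameter, and the lower bound for $w$ follows.

Consequently $\int_{P_+}|\nabla u_t-x_t|^k\pi\,dy\le C_k$ for every $k$. A small negative power of $\pi$ is integrable, so H\"older's and Morrey's inequalities bound the oscillation of $u_t-\la y,x_t\ra$ on $P_+$. At $y=\nabla\psi_t(x_t)$ this function equals $-w_0-\log J(x_t)$. Finally, $\sum_\gamma\coth(\gamma(x_t)/2)\gamma=\nabla\psi_t(x_t)$ is bounded. Pairing with $\rho$ gives $\gamma(x_t)\ge c$ for all $\gamma\in\Phi_+$. So $\log J(x_t)=2\rho(x_t)+O(1)$.
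\end{proof}

\begin{proof}[Proof of Proposition \ref{drift}]
The bound $|\psi_t-\Psi_{x_t}|\le C$ is the Legendre transform of \eqref{u}. Let $\bar y_t$ be the barycenter of $\nu_t$. Since $\int\nabla w\,e^{-w}dx=0$,
\begin{equation}\label{bar}
\bar y_t-2\rho=\sum_{\gamma\in\Phi_+}\gamma\int_{\fa_+}\frac{2e^{-w}}{e^{\gamma(x)}-1}\,dx .
\end{equation}
Together with \eqref{KKT}, this gives $\la\bar y_t-\bar y_\Lambda,\Lambda\ra\ge0$.

By \eqref{h}, $\partial_tu_t=h-\int h\,d\nu_t$. Put $f=h-\ell$, which is bounded, and let $\|f\|$ be its norm in $L^2(\nu_\Lambda)$. Then
$$\frac d{dt}\int u_t\,d\nu_\Lambda=-\int f(e^f-1)\,d\nu_\Lambda-\la\bar y_t-\bar y_\Lambda,\Lambda\ra\le-c\|f\|^2-\la\bar y_t-\bar y_\Lambda,\Lambda\ra .$$
On the other hand, $\int u_t\,d\nu_\Lambda=\sum c_\alpha\alpha(x_t)+O(1)$ by \eqref{u}. Therefore
\begin{equation}\label{energy}
\sum c_\alpha\alpha(x_t)+\int_0^t\big(\|f\|^2+\la\bar y_s-\bar y_\Lambda,\Lambda\ra\big)ds\le C .
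\end{equation}
All terms are non-negative, so (b) holds.

Next, $\int(y-\bar y_\Lambda)u_t\,d\nu_\Lambda=\mathcal Cx_t+O(1)$. The time derivative of this integral is
$$\mathcal C\Lambda+\int(y-\bar y_\Lambda)f\,d\nu_\Lambda=\mathcal C\Lambda+\bar y_t-\bar y_\Lambda+O(\|f\|^2),$$
because $\nu_t=e^f\nu_\Lambda$. By \eqref{energy},
\begin{equation}\label{linear}
\mathcal C(x_t-t\Lambda)=\int_0^t(\bar y_s-\bar y_\Lambda)\,ds+O(1).
\end{equation}
Now (a) follows from $|\bar y_s-\bar y_\Lambda|\le C\|f\|$ and \eqref{energy}. Pairing \eqref{linear} with $\Lambda$ gives (c).

For (d), note that $\bar y_s-\bar y_\Lambda$ vanishes on the center, and that $\Lambda$ is central. Since $\mathcal C$ is positive definite, \eqref{linear} gives $|x_t-t\Lambda|\le C(1+a_t)$. Choose $\alpha$ with $c_\alpha=0$ and pair \eqref{linear} with its fundamental coweight. By \eqref{bar} and Lemma \ref{C0}, the integrand is at least $ce^{-\alpha(x_s)}$. Hence
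$$\int_0^te^{-a_s}ds\le C_0(1+a_t).$$
If $e^k>C_0$, this is incompatible with $a_t\le\log t-k$ holding for all large $t$.
\end{proof}

\begin{prop}\label{general}
For any initial metric, $\sup_G|\psi_t-\Psi_{t\Lambda}|=o(t)$.
\end{prop}

\begin{proof}
For invariant initial metrics this follows from Proposition \ref{drift}(a). So it suffices to compare two solutions $\psi_t,\psi_t'$. Let $m$ be large and divisible, and let $\|\cdot\|_t$ be the $L^2$-norm on $H^0(M,K_M^{-m})$ at time $t$. We use three results.
\begin{itemize}
\item[(1)] The Bergman function is bounded above and below along the flow \cite{CW}. That is, $m\psi_t=\log\sup_f\big(|f|^2/\|f\theta^m\|_t^2\big)+O(1)$.
\item[(2)] There are a basis $s_j$ and real numbers $d_j$ such that $\|\sum c_js_j\|_t=e^{o(t)}\max_j|c_j|e^{d_jt}$, uniformly in $(c_j)$. See \cite[Proposition 2.5, (2.2) and Section 3]{CSW}.
\item[(3)] The filtration defined by $\lim t^{-1}\log\|s\|_t$ is independent of the initial metric, up to a shift \cite[Corollary 1.4]{HL}.
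\end{itemize}
Two bases adapted to one filtration differ by a block triangular matrix. So (2) and (3) give a number $d$ with $\log(\|s\|'_t/\|s\|_t)=dt+o(t)$, uniformly in $s\ne0$. By (1), $\psi'_t-\psi_t=-2dt/m+o(t)$ uniformly on $G$. The normalization of the potentials forces $d=0$.
\end{proof}

\section{Growth of curvature}

\begin{prop}\label{lower}
Let $t_0\ge3$, $\xi\in\fa_+$ and $D\ge2$, and suppose that $|\psi_{t_0}-\Psi_\xi|\le\log D$. Then for each simple root $\alpha$,
$$Q(t_0)\ge D^{-C}e^{\alpha(\xi)/6}.$$
If $\omega_0$ is $K\times K$-invariant, then $Q(t_0)\ge D^{-C}e^{\alpha(\xi)/3}$. The constant $C$ is independent of $t_0,\xi,D$.
\end{prop}

\begin{proof}
Put $\eps=e^{-\alpha(\xi)/2}$, $\xi'=\xi-\frac12\alpha(\xi)\alpha^\vee$ and $p=\exp(\xi'/2)$. Then
$$\xi'\in\fa_+,\qquad\alpha(\xi')=0,\qquad v(\xi'-\xi)=0,\qquad\Psi_\xi(p)=2\rho(\xi).$$
Let $L$ be the Levi subgroup with roots $\pm\alpha$, and let $U^\pm$ be the unipotent radicals of the corresponding parabolic subgroups. The point $p$ is central in $L$.

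\emph{Step 1: an embedding.} Fix linearly independent $\mu_1,\dots,\mu_{r-1}\in\mathfrak M\cap\alpha^\perp$. Take $m$ large and divisible, so that $K_M^{-m}$ is very ample and $mP_+$ has vertices in $\mathfrak M$. We can then fix $\mu_0\in\mathfrak M\cap\alpha^\perp$ in the interior of $mP$, positive on the other simple coroots, with all $\mu_0+\mu_j$ and $\mu_0+\alpha$ in $mP_+$.

Embed $M$ by $\Phi:M\to\PP^N$, using as homogeneous coordinates $\zeta$ the matrix coefficients of the $V_\mu$ in unitary bases, multiplied by $e^{-\mu(\xi)/2}$. For $x\in\fa_+$ we have $\log|\zeta|^2=m\,v(x-\xi)+O(1)$. So Lemma \ref{schwarz} gives
\begin{equation}\label{FS}
\Phi^*\omega_{FS}\le D^C\omega(t),\qquad t\in[t_0-2,t_0].
\end{equation}

Let $e_0$ be a unit highest weight vector of $V_{\mu_0}$, and $\zeta_0=e^{-\mu_0(\xi)/2}\la ge_0,e_0\ra$. Since $\mu_0$ is interior to $mP$, $\zeta_0$ vanishes on $M\setminus G$. Thus $\{\zeta_0\neq0\}$ is the big cell $U^-LU^+\subset G$. We have $\zeta_0(p)=1$ and $|\zeta(p)|\le C$. By \eqref{FS}, $|\zeta_0|\ge c|\zeta|$ on a ball $B(p,D^{-C})$.

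\emph{Step 2: coordinates.} Write $g=u^-lu^+$. Let $\bar l\in\mathrm{SL}_2(\C)$ be a lift, defined up to sign, of the image of $l$ in $\mathrm{PGL}_2(\C)$. Let $z_1,z_2,z_3$ be exponential coordinates of $\bar l$ at the identity. As the remaining coordinates $w$ we take
$$e^{-\mu_j(\xi)/2}\mu_j(l),\qquad\frac{\la gX_{-\gamma}e_0,e_0\ra}{\la ge_0,e_0\ra},\qquad\frac{\la ge_0,X_{-\gamma}e_0\ra}{\la ge_0,e_0\ra},$$
where $1\le j<r$, $\gamma\in\Phi_+\setminus\{\alpha\}$, and $X_{-\gamma}$ is a root vector. Each $w$ is the quotient by $\zeta_0$ of a fixed linear form in $\zeta$. Hence $|\nabla w|(p)\le D^C$.

The last two families depend only on $u^+$ and on $u^-$, respectively, and $\la\mu_0,\gamma^\vee\ra\ne0$. So the Jacobian of $(z,w)$ at $p$ with respect to $du^-dl\,du^+$ is a nonzero constant independent of $\xi$. At $p$,
$$dV_G=c\,e^{(2\rho-\alpha)(\xi')}du^-dl\,du^+=c\,\eps^2e^{2\rho(\xi)}du^-dl\,du^+ .$$
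By \eqref{h}, Lemma \ref{jets} applies at $p$ with $k=3$ and $\delta=D^C\eps^2$, after replacing $D$ by a power.

\emph{Step 3: arbitrary metrics.} The $U^+$-fixed vectors in $V_{\mu_0+\alpha}$ form the $L$-module $\mu_0\otimes\mathrm{Ad}$. Hence the entries of $\eps\,\mathrm{Ad}(\bar l)$ are also quotients by $\zeta_0$ of fixed linear forms in $\zeta$. Since $|\bar l|^2\le C|\mathrm{Ad}(\bar l)|$, the map $\eps^{1/2}\bar l$ is bounded on each set $|\zeta_0|\ge c|\zeta|$.

Apply Lemma \ref{bern} with $R=1$ and a cut-off function pulled back from $\PP^N$. By \eqref{FS}, we get $|\nabla(\eps^{1/2}\bar l)|\le D^C$ on $B(p,D^{-C})$. The function $f=\eps^{1/2}\tr\bar l$ is critical at $p$, and its Hessian in $z$ is $\eps^{1/2}$ times a fixed non-degenerate form. By \eqref{dethess},
$$\eps^{3/2}\le D^CQ^{3/2}\eps^2 .$$
This is the first assertion.

\emph{Step 4: invariant metrics.} Let $K_\alpha=K\cap[L,L]$. Conjugation by $K_\alpha$ fixes $p$ and acts irreducibly on the span of the $\partial/\partial z_i$. So the metric on that span is a multiple of the standard one. By \eqref{detg}, the orbit $K_\alpha p$ has diameter at most $D^C\eps^{1/3}$.

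If this diameter were less than $c\min\{Q^{-1/2},D^{-C}\}$, the center of mass of the orbit would be a fixed point of $K_\alpha$ in $B(p,D^{-C})\subset G$. But left translations have no fixed point in $G$. Since $Q\ge1$, it follows that $Q\ge D^{-C}\eps^{-2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For the lower bounds $\kappa/6$ and $\kappa/3$, apply Proposition \ref{lower} with $\xi=t_0\Lambda$. By Proposition \ref{general} we may take $\log D=o(t_0)$.

It remains to prove \eqref{poly} when $\kappa=0$. Apply Proposition \ref{lower} with $\xi=x_t$ and bounded $D$. This gives $Q(t)\ge ce^{a_t/3}$. Some $c_\alpha$ vanishes as there is no soliton, so Proposition \ref{drift}(d) applies.

For the upper bound, let $\Lambda_0$ be the central component of $\Lambda$, and let $\Phi$ be translation by $\exp(-t_0\Lambda_0/2)$. Fix a K\"ahler metric $\hat\omega=\ddb\hat\psi$ in $2\pi c_1(M)$. Then $\Phi^*\hat\psi=\Psi_{t_0\Lambda_0}+O(1)$, and $|\Lambda-\Lambda_0|\le C_M\kappa$. So
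$$|\psi_{t_0}-\Phi^*\hat\psi|\le C_M\kappa t_0+o(t_0).$$
Lemma \ref{schwarz} bounds $\Phi^*\hat\omega$ by a multiple of $\omega(t)$, and \eqref{h} bounds the ratio of the volume forms. Thus $\omega(t)$ is $N$-equivalent to $\Phi^*\hat\omega$ on $[t_0-2,t_0]$, with $\log N\le C_M\kappa t_0+o(t_0)$ for a larger $C_M$. The estimate of Sherman and Weinkove gives $Q(t_0)\le CN^4$.
\end{proof}

\section{The two $\mathrm{SO}_4(\C)$-manifolds}

\subsection{A family of hypersurfaces}
Write $G=(\mathrm{SL}_2(\C)\times\mathrm{SL}_2(\C))/\pm1$, with positive roots $\alpha,\beta$. We use coordinates $a=\alpha(x)/2$, $b=\beta(x)/2$ on $\fa$, and the dual coordinates $(p,q)$. Then $2\rho=(2,2)$, $\pi=cp^2q^2$, and the polytope of $M_i$ in \cite{LTZ} becomes
$$P_+=\{0\le p\le3,\ 0\le q\le q_i(p)\}.$$

The mean of $p$ under $\pi\,dy$ is $96/49<2$ for $M_1$. It is smaller for $M_2$, since $q_2/q_1$ is non-increasing. The mean of $p$ under $e^{\lambda p}\pi\,dy$ increases to $3$ as $\lambda\to\infty$, so it equals $2$ for a unique $\lambda>0$. This is \eqref{lambda}. For this $\lambda$, the mean of $q$ is the mean of $\frac34q_i(p)$. It exceeds $2$, because $q_i(p)>6-\frac53p$ on $(0,3)$. By \eqref{KKT}, $\Lambda=(\lambda,0)$ and $c_\beta>0$. For invariant flows, Proposition \ref{drift}(b) and (c) then give $x_t=t\Lambda+O(1)$.

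Let $[A:B]$ be coordinates on $\PP^7$, where $A,B$ are $2\times2$ matrices. Let $Y_1\subset\PP^7\times\PP^3$ be the blow-up of $\{B=0\}$, with exceptional divisor $E\cong\PP^3\times\PP^3$. Let $Y_2$ be the blow-up of $Y_1$ along $\PP^3\times\{\det B=0\}\subset E$. Equivalently, $Y_2$ is the closure of the graph of $[(\det B)A:B\otimes B\otimes B]$. These embeddings give K\"ahler forms $\omega_Y=\ddb\hat\psi$ on $Y=Y_1,Y_2$, with
\begin{align*}
\hat\psi&=3\log(|A|^2+|B|^2)+3\log|B|^2&&\text{on }Y_1,\\
\hat\psi&=2\log(|A|^2+|B|^2)+\log|B|^2+\log(|\det B|^2|A|^2+|B|^6)&&\text{on }Y_2 .
\end{align*}

For $0\le\eps\le1$, let $M^\eps\subset Y$ be the proper transform of the quadric $\det A=\eps\det B$. Away from $\{A=0\}$ these hypersurfaces form a smooth family, including at $\eps=0$. For $\eps>0$, $M^\eps$ is a $G$-manifold, with $G=\{\det A=\det B=1\}/\pm1$ embedded by $[\eps^{1/2}A:B]$. By adjunction, $\hat\psi$ restricts to a positively curved metric on its anticanonical bundle. Its potential on $G$ is $\hat\psi_\eps=\hat\psi(\eps^{1/2}A,B)$. At $\exp(x/2)$ we have $|A|^2=2\cosh a$ and $|B|^2=2\cosh b$, so
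\begin{equation}\label{trop}
\hat\psi_\eps=v(a+\log\eps,\,b)+O(1)\qquad(a,b\ge0).
\end{equation}
In particular $M^\eps$ has polytope $P_+$, and so $M^\eps\cong M$ by \cite{AK}. The manifold $M_1$ is one of the blown-up quadrics of \cite{Del3}.

Let $d\mu_\eps$ be the volume form on $M^\eps$ defined by $e^{-\hat\psi}$ and the Poincar\'e residue of $dA\,dB/(\det A-\eps\det B)$. By scaling, $d\mu_\eps=c\,\eps^2e^{-\hat\psi_\eps}dV_G$. Away from a fixed neighborhood of $\{A=0\}$, we have $d\mu_\eps\asymp\omega_Y^6$. Near $\{A=0\}$ we use the chart
$$A=z,\qquad B=\begin{pmatrix}1&w_1\\w_2&w_1w_2+s\end{pmatrix},\qquad w=(w_1,w_2,s),$$
with $z,w$ bounded. Four such charts, obtained by permuting rows and columns, cover $\{A=0\}$. In this chart,
\begin{equation}\label{chart}
M^\eps=\{\det z=\eps s\},\qquad d\mu_\eps\asymp\Big|\operatorname{Res}\frac{dz\,dw}{\det z-\eps s}\Big|^2=\eps^{-2}|dz\,dw_1dw_2|^2 .
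\end{equation}
Let $o$ be the origin of the chart. As a point of $M$ it does not depend on $\eps$.

Fix $t_0\ge3$, put $\eps=e^{-\lambda t_0}$, and identify $M$ with $M^\eps$. By \eqref{trop}, $\Psi_{t_0\Lambda}=\hat\psi_\eps-2\log\eps+O(1)$. Lemma \ref{schwarz} and \eqref{h} give, for $t\in[t_0-2,t_0]$,
\begin{equation}\label{basic}
\omega_Y\le D\,\omega(t),\qquad D^{-1}d\mu_\eps\le\omega(t)^6\le D\,d\mu_\eps .
\end{equation}
Here $\log D=o(t_0)$ in general, by Proposition \ref{general}. For invariant flows $D$ is bounded, since $x_t=t\Lambda+O(1)$.

\subsection{The lower bound}
Apply Lemma \ref{jets} at $o$, with coordinates $(z,w_1,w_2)$, $k=4$ and $f=s=\eps^{-1}\det z$. The gradient bounds follow from \eqref{basic}, and $\delta=CD\eps^{-2}$ by \eqref{chart}. We obtain $\eps^{-4}\le D^CQ^2\eps^{-2}$, that is,
\begin{equation}\label{sharp}
Q(t_0)\ge D^{-C}e^{\lambda t_0}.
\end{equation}
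This proves both lower bounds in Theorem \ref{so4}.

\subsection{The metric near $\{A=0\}$}
From now on $\omega_0$ is invariant. Let $\sigma\ge\sigma'$ be the singular values of $A/|B|$ on $M^\eps\subset Y$, and put
$$\tau=|\det B|^2/|B|^4,\qquad\varrho=\sigma^{2/3}+\eps^{1/2}.$$

\begin{prop}\label{metric}
For $t\in[t_0-1,t_0]$, in the chart \eqref{chart} and where $\sigma\le1$,
$$\omega(t)\asymp\varrho^{-1}\ddb|z|^2+\ddb|w|^2 .$$
\end{prop}

We need two lemmas, both valid for $t\in[t_0-2,t_0]$. Note that
\begin{equation}\label{sigma}
\sigma^2=\frac{\eps e^a}{2\cosh b},\qquad\sigma\sigma'=\eps\sqrt\tau,\qquad e^{-2a}=\frac{\sigma'^2}{\sigma^2}=\frac{\eps^2\tau}{\sigma^4}.
\end{equation}
Let $\eta=\psi_a$. This is the length of the moment map of the $\mathrm{SU}(2)$ acting on $A$ from the left. So $\eta$ is bounded and continuous on $M$, and it is smooth where it is positive. By \eqref{basic}, any fixed smooth function of $[B]\in\PP^3$ has bounded gradient and Laplacian.

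\begin{lem}\label{eta}
We have $\eta>0$ where $\sigma>\sigma'$, and $\eta\ge c$ where $\sigma\ge1$. On $\{B\neq0,\ \sigma>\sigma'\}$,
\begin{gather}
\eta^2|\nabla\eta|^2\le C\sigma^4,\qquad\eta^3\le C\sigma^4,\label{e1}\\
\la\nabla\log\sigma^2,\nabla\eta\ra=1,\qquad\la\nabla\tau,\nabla\eta\ra=0,\qquad\Delta\log\sigma^2\ge2/\eta-C,\label{e2}\\
\Delta\eta\le2\coth a+C|\nabla\eta|,\qquad(\partial_t-\Delta)\eta=\eta-2\coth a.\label{e3}
\end{gather}
\end{lem}

\begin{proof}
By continuity it is enough to compute where $0<a,b<\infty$. By \eqref{basic}, $\psi_{aa}\ge c\,\partial_a^2\log(\eps\cosh a+\cosh b)$. Integrating from $a=0$ gives
$$\eta\ge c\,\frac{\sigma^2-\sigma'^2}{1+\sigma^2+\sigma'^2}.$$
Since $\sigma'^2\le\eps\sqrt\tau\le\frac12$, the first assertions follow.

Formula \eqref{lap} reads $\Delta f=\psi^{ij}f_{ij}+2f_a/\psi_a+2f_b/\psi_b$, and it gives $\la\nabla f,\nabla\eta\ra=f_a$. The form $\ddb\log\cosh b$ is the Fubini-Study form of $\PP^3$, so
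\begin{equation}\label{base}
\Delta\log\cosh b=\frac{\psi^{bb}}{\cosh^2b}+\frac{2\tanh b}{\psi_b}\le C .
\end{equation}
Together with \eqref{sigma}, this proves \eqref{e2}. Differentiating the logarithm of \eqref{MA} in $a$ gives $\Delta\eta=2\coth a-\eta-h_a$. Since $\partial_t\eta=-h_a$ and $|h_a|\le C|\nabla\eta|$, we get \eqref{e3}.

Finally, $\det D^2\psi=\psi_{aa}/\psi^{bb}$, and $e^{-\psi}\le C\eps^2e^{-6b}$ because $(0,6)\in P_+$. By \eqref{MA} and \eqref{base},
$$\eta^2\psi_{aa}\le Ce^{-\psi}\frac{\psi^{bb}}{\psi_b^2}\sinh^2a\,\sinh^2b\le C\eps^2e^{2a-2b}\le C\sigma^4 .$$
As $|\nabla\eta|^2=\psi_{aa}$, this is the first part of \eqref{e1}. The second part follows by integrating in $a$.
\end{proof}

The key estimate is a converse to $\eta^3\le C\sigma^4$. Its proof is in the spirit of Caffarelli's contraction theorem \cite{Caf}.

\begin{lem}\label{barrier}
On $\{\sigma\le1\}$ we have $\sigma^{4/3}\le C\big(\eta+(\eps^2\tau)^{1/3}+\eps\big)$.
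\end{lem}

\begin{proof}
Let $\delta<1$ and $k_1,k_2\ge1$ be constants to be chosen, with $\delta k_1^3\ge2$. Put
$$S=\eta+\delta(\tau+\eps),\qquad\vartheta=k_1\eps^{2/3}S^{1/3},\qquad N=\eta+\vartheta,$$
$$F(N)=\log N-2\log(1+k_2\sqrt N),\qquad\phi=1/F'=N+k_2N^{3/2}.$$
It suffices to bound $H=\frac23\log\sigma^2-F(N)$ from above. Indeed, we then have $\sigma^{4/3}\le CN$, and $\eps^{2/3}\eta^{1/3}\le\eps+\eta$.

Consider a maximum point of $H$ on the compact set $\{\sigma\le1\}$. If $\sigma=1$ or $k_2\sqrt N\ge1$ there, then $N$ is bounded below, and $H$ is bounded above. If $k_2\sqrt N<1$ and $\sigma^{4/3}\le N$, then $H\le2\log2$. We show that the remaining case,
$$\sigma<1,\qquad k_2\sqrt N<1,\qquad\sigma^{4/3}>N,$$
cannot occur. In the rest of the proof, $C$ is independent of $\delta,k_1,k_2$.

By \eqref{sigma} and $\vartheta^3\ge\delta k_1^3\eps^2\tau$,
\begin{equation}\label{b1}
e^{-2a}\le\frac{\eps^2\tau}{N^3}\le\frac1{\delta k_1^3}\frac\vartheta N\le\frac12 .
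\end{equation}
So $\sigma>\sigma'$, and $H$ is smooth near the point. Put $\vartheta'=\vartheta/(3S)$ and $N'=1+\vartheta'$. Then $\vartheta'\le\vartheta/(3\eta)$ and $N'\le N/\eta$. Also
$$\nabla N=N'\nabla\eta+\delta\vartheta'\nabla\tau,\qquad\Delta N\le N'\Delta\eta+C\delta\vartheta',$$
since $\vartheta$ is concave in $S$.

Pair $\nabla H=0$ with $\nabla\eta$. By \eqref{e2}, $N'|\nabla\eta|^2=\frac23\phi$. Hence $|\nabla\eta|^2\le\phi\le2N$, and
$$|\nabla N|^2\ge\frac{\la\nabla N,\nabla\eta\ra^2}{|\nabla\eta|^2}=\frac23\phi N' .$$
Using \eqref{e2}, \eqref{e3} and $\phi'=1+\frac32k_2\sqrt N$, we obtain
\begin{align*}
\phi\,\Delta H&=\tfrac23\phi\,\Delta\log\sigma^2-\Delta N+\frac{\phi'}\phi|\nabla N|^2\\
&\ge\frac{4N}{3\eta}+\frac23N'-2N'\coth a-C\delta\vartheta'+(k_2-C)N'\sqrt N\\
&=\frac43\Big(\frac\vartheta\eta-\vartheta'\Big)-2N'(\coth a-1)-C\delta\vartheta'+(k_2-C)N'\sqrt N .
\end{align*}
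By \eqref{b1}, $2N'(\coth a-1)\le8N'e^{-2a}\le8\vartheta/(\delta k_1^3\eta)$. Therefore
$$\phi\,\Delta H\ge\Big(\frac89-C\delta-\frac8{\delta k_1^3}\Big)\frac\vartheta\eta+(k_2-C)N'\sqrt N .$$
Choose $\delta$ small, and then $k_1,k_2$ large. The right side is then positive, which is impossible at a maximum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{metric}]
Let $o_1$ be a point of the chart with $\sigma\le1$, and put $R=\varrho(o_1)$. We claim that
\begin{equation}\label{dz}
|\nabla z|^2(o_1)\le CR,\qquad t\in[t_0-1,t_0].
\end{equation}
By \eqref{basic} we may assume that $R$ is smaller than any fixed constant. Let $\chi_0$ be a cut-off function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a large constant $k$, put
$$\chi=\chi_0\big(R^{-2}|w-w(o_1)|^2\big)\,\chi_0\big(k^{-1}R^{-2}\eta\big).$$
By \eqref{e1}, $\chi(o_1)=1$ if $k$ is large.

On the support of $\chi$ we have $\eta\le2kR^2$. So $\sigma<1$ there when $R$ is small, by Lemma \ref{eta}. Since $\eps\le R^2$, we also have there
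$$\eps\sqrt\tau\le\eps\sqrt{\tau(o_1)}+C\eps R\le CR^3,$$
with $C$ independent of $k$. Lemma \ref{barrier} now gives $\sigma^4\le Ck^3R^6$ on the support.

On the part of the support where $\eta\ge kR^2$, \eqref{e1} gives $\sigma^4\ge ck^3R^6$. So $e^{-2a}\le Ck^{-3}$ there, by \eqref{sigma}. Fix $k$ so that this is at most $\frac12$. On that part, \eqref{e1} and \eqref{e3} give $|\nabla\eta|^2\le CR^2$ and $|(\partial_t-\Delta)\eta|\le C$. Hence
$$|\nabla\chi|^2+|(\partial_t-\Delta)\chi|\le CR^{-2}.$$
As $|z|^2\le CR^3$ on the support, Lemma \ref{bern} proves \eqref{dz}.

Let $\tilde\omega=\varrho^{-1}\ddb|z|^2+\ddb|w|^2$. By \eqref{dz} and \eqref{basic}, $\tilde\omega\le C\omega$ on $M^\eps$. In the ambient $\C^7$, $\tilde\omega$ has volume density comparable to $\varrho^{-4}$, and
$$|d(\det z-\eps s)|^2_{\tilde\omega}\asymp\varrho|z|^2+\eps^2\asymp\varrho^4 .$$
By \eqref{chart}, $\tilde\omega^6\asymp d\mu_\eps\asymp\omega^6$ on $M^\eps$. The two metrics are therefore uniformly equivalent.
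\end{proof}

\subsection{Completion of the proof of Theorem \ref{so4}}
(a) Where $\sigma\ge\frac14$, and near $E$, \eqref{basic} gives $\omega\asymp\omega_Y$, and the hypersurfaces $M^\eps$ are uniformly smooth. So the curvature is bounded outside $\{\sigma\le\frac12\}$, by \cite{SW}.

Now let $\sigma(o_1)\le\frac12$ and $R=\varrho(o_1)$. In the coordinates $z'=R^{-3/2}z$, $w'=R^{-1}(w-w(o_1))$, the equation of $M^\eps$ is
$$\det z'-\eps R^{-2}s'=\mathrm{const}.$$
At $o_1$, the differential of the left side has size comparable to $|z'|+\eps R^{-2}\asymp1$. So $M^\eps$ is a graph over a coordinate ball of fixed radius, on which $\varrho\asymp R$. By Proposition \ref{metric}, $R^{-2}\omega(t)$ is uniformly equivalent to the Euclidean metric on this ball for $t\in[t_0-cR^2,t_0]$. Parabolic rescaling and \cite{SW} give
$$|\Rm|(o_1,t_0)\le C\varrho(o_1)^{-2}\le C\eps^{-1}.$$
Together with \eqref{sharp}, this proves (a).

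(b) Take $t_0=t_j$, and use the coordinates $z'=\eps^{-3/4}z$, $w_i'=\eps^{-1/2}w_i$ on $M^\eps$. Their domains exhaust $\C^4\times\C^2$, and $\eps^{-1/2}s=\det z'$. By Proposition \ref{metric}, $\eps^{-1}\omega(t)$ is uniformly equivalent there to the product of \eqref{model} with the Euclidean metric of $\C^2$. This product is complete. By \cite{SW}, the parabolically rescaled flows subconverge smoothly to a complete K\"ahler-Ricci flow. Its scalar curvature vanishes by Perelman's bound. The evolution equation of the scalar curvature then shows that the limit $\omega_\infty$ is Ricci-flat.

The holomorphic function $\det z'$ has bounded gradient for $\omega_\infty$. It is non-constant and has a critical point. On a complete flat manifold, a holomorphic function with bounded gradient has parallel differential. So $\omega_\infty$ is not flat.

Finally, let $\begin{pmatrix}0&\zeta\\-\bar\zeta&0\end{pmatrix}\in\mathfrak{su}(2)$ act on $B$ from the right. This gives the Killing field with $(1,0)$-part
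$$\zeta\,\partial_{w_1}+\bar\zeta\big(w_1\,z\!\cdot\!\partial_z+w_1^2\,\partial_{w_1}-s\,\partial_{w_2}\big).$$
After multiplication by $\eps^{1/2}$, it converges to $\zeta\,\partial_{w_1'}$. The left action gives $\zeta\,\partial_{w_2'}$ in the same way. Thus the real and imaginary parts of each $\partial_{w_i'}$ are both Killing for $\omega_\infty$, so these holomorphic fields are parallel. By de Rham's theorem, $\omega_\infty$ is the product of a flat $\C^2$ with the quotient metric on $\C^4$. The latter is complete, Ricci-flat, non-flat and uniformly equivalent to \eqref{model}. \qed

\subsection{Remarks on Theorems \ref{main} and \ref{so4}}
For $M_1$ and $M_2$ we have $\kappa=2\lambda$, so the true exponent for invariant flows is $\kappa/2$. The general bound $\kappa/3$ detects the vanishing three-spheres of the conifolds $\det z=\eps s$ with $s\ne0$ fixed. The largest curvature occurs where $s$ also vanishes.

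We have not proved the upper bound in Theorem \ref{so4}(a), or \eqref{poly}, for non-invariant initial metrics. Nor have we found the exact exponent for the $\mathrm{Sp}_4(\C)$-manifold of \cite{LTZ}. We expect the metric on $\C^4$ in Theorem \ref{so4}(b) to be the one of \cite{CR,Sz} whose tangent cone is the product of $\C$ with the conifold, but we do not prove this.

\begin{thebibliography}{CCHZ}
\bibitem[AK]{AK} V. Alexeev and L. Katzarkov, On K-stability of reductive varieties, Geom. Funct. Anal. 15 (2005).
\bibitem[Ba]{Bam} R. Bamler, Convergence of Ricci flows with bounded scalar curvature, Ann. of Math. 188 (2018).
\bibitem[Caf]{Caf} L. Caffarelli, Monotonicity properties of optimal transportation and the FKG and related inequalities, Comm. Math. Phys. 214 (2000).
\bibitem[Cao]{Cao} H.-D. Cao, Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds, Invent. Math. 81 (1985).
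\bibitem[CSW]{CSW} X. Chen, S. Sun and B. Wang, K\"ahler-Ricci flow, K\"ahler-Einstein metric, and K-stability, Geom. Topol. 22 (2018); arXiv:1508.04397.
\bibitem[CW]{CW} X. Chen and B. Wang, Space of Ricci flows (II), Part B, J. Differential Geom. 116 (2020).
\bibitem[CCHZ]{CCHZ} C. Cifarelli, R. Conlon, M. Hallgren and J. Zhang, Finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I, arXiv:2609.16733.
\bibitem[CR]{CR} R. Conlon and F. Rochon, New examples of complete Calabi-Yau metrics on $\C^n$ for $n\ge3$, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).
\bibitem[dBS]{dBS} M. de Borbon and C. Spotti, Some models for bubbling of (log) K\"ahler-Einstein metrics, arXiv:2309.03705.
\bibitem[De1]{Del1} T. Delcroix, K\"ahler-Einstein metrics on group compactifications, Geom. Funct. Anal. 27 (2017).
\bibitem[De2]{Del2} T. Delcroix, K-stability of Fano spherical varieties, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
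\bibitem[De3]{Del3} T. Delcroix, Examples of K-unstable Fano manifolds, Ann. Inst. Fourier 72 (2022).
\bibitem[Do]{Don} S. Donaldson, K\"ahler geometry on toric manifolds, and some other manifolds with large symmetry, Handbook of Geometric Analysis, No. 1 (2008).
\bibitem[HL]{HL} J. Han and C. Li, Algebraic uniqueness of K\"ahler-Ricci flow limits and optimal degenerations of Fano varieties, Geom. Topol. 28 (2024); arXiv:2009.01010.
\bibitem[LPY]{LPY} J.-H. Lee, K.-D. Park and S. Yoo, K-stability of Gorenstein Fano group compactifications with rank two, arXiv:2203.11058.
\bibitem[LL]{LL} Yan Li and Z. Li, Equivariant $\mathbb R$-test configurations and semistable limits of $\mathbb Q$-Fano group compactifications, arXiv:2103.06439.
\bibitem[LTZ]{LTZ} Yan Li, G. Tian and X. Zhu, Singular limits of K\"ahler-Ricci flow on Fano $G$-manifolds, arXiv:1807.09167.
\bibitem[LZZ]{LZZ} Yan Li, B. Zhou and X. Zhu, K-energy on polarized compactifications of Lie groups, J. Funct. Anal. 275 (2018).
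\bibitem[Li]{Li} Yang Li, A new complete Calabi-Yau metric on $\C^3$, Invent. Math. 217 (2019).
\bibitem[MT]{MT} M. Miao and G. Tian, A note on K\"ahler-Ricci flow on Fano threefolds, arXiv:2210.15263.
\bibitem[ST]{ST} N. Sesum and G. Tian, Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman), J. Inst. Math. Jussieu 7 (2008).
\bibitem[SW]{SW} M. Sherman and B. Weinkove, Interior derivative estimates for the K\"ahler-Ricci flow, Pacific J. Math. 257 (2012); arXiv:1107.1853.
\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, Degenerations of $\C^n$ and Calabi-Yau metrics, Duke Math. J. 168 (2019).
\bibitem[TZh]{TZh} G. Tian and Z. Zhang, Regularity of K\"ahler-Ricci flows on Fano manifolds, Acta Math. 216 (2016).
\bibitem[TZ]{TZ} G. Tian and X. Zhu, Horosymmetric limits of K\"ahler-Ricci flow on Fano $G$-manifolds, arXiv:2209.05029.
\bibitem[WZ]{WZ} X.-J. Wang and X. Zhu, K\"ahler-Ricci solitons on toric manifolds with positive first Chern class, Adv. Math. 188 (2004).
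\bibitem[XZ]{XZ} T. Xu and Z. Zhang, Collapsed finite time singularities of the K\"ahler-Ricci flow on complex surfaces are of Type I, arXiv:2609.18834.
\end{thebibliography}
\end{document}
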